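\documentclass[final,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator*{\argmin}{Arg\,min}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Exact reconstruction from deterministic frequencies]{Exact Reconstruction from an Almost Linear Number of Deterministic Fourier Coefficients}
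\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, without randomness, a set of $s^{1+\varepsilon}(\log n)^{O(1/\varepsilon)}$ frequencies, of modulus barely larger than $n$ at most, from which total variation minimization recovers every complex measure on the circle having at most $s$ atoms at mutual distance at least $2/n$. The exponent of $s$ is optimal up to $\varepsilon$. Earlier deterministic choices of frequencies had exponent $2$.

For every $N$, the same method selects $s^{1+\varepsilon}(\log N)^{O(1/\varepsilon)}$ rows of the discrete Fourier matrix from which basis pursuit stably recovers all $s$-sparse vectors. It also gives a deterministic sparse Fourier transform whose running time has this size.
\end{abstract}
\maketitle

\section*{Introduction}
Compressed sensing began with the Fourier transform. Cand\`es, Romberg and Tao \cite{CRT} proved that $\ell_1$-minimization recovers a sparse vector from a few Fourier coefficients drawn at random. De Castro and Gamboa \cite{dCG} carried the problem over to measures. For \emph{nonnegative} targets they showed that no randomness is needed: $2s+1$ moments suffice for $s$ atoms, and this yields deterministic design matrices. For \emph{signed} targets with separated atoms, the number of moments they use depends on the separation and not on $s$. The present paper gives a signed counterpart of their deterministic theorem for trigonometric moments.

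Let $\T=\R/\Z$ and $e(t)=\exp(2\pi\imath t)$. The moments of a finite complex measure $\mu$ on $\T$ are
\[c_k(\mu)=\int_\T e(kt)\dd\mu(t),\qquad k\in\Z .\]
The target is a measure $\sigma$ with at most $s$ atoms, whose positions and weights are unknown. We observe $c_k(\sigma)$ for $k$ in a finite set $\Lambda$, and we solve the \emph{Beurling minimal extrapolation} problem
\begin{equation}\label{BME}\tag{$\mathrm{BME}$}
\sigma^\star\in\argmin_{\mu}\ \norm{\mu}_{TV}\quad\text{s.t.}\quad c_k(\mu)=c_k(\sigma)\ \text{ for all }k\in\Lambda .
\end{equation}
When $\sigma$ and $\mu$ are restricted to the grid $\G=\{0,1/N,\dots,(N-1)/N\}$, this is basis pursuit with the rows of the discrete Fourier matrix indexed by $\Lambda$.

\subsection*{The question}
Cand\`es and Fernandez-Granda \cite{CF14} proved that the whole band $\Lambda=\{-n,\dots,n\}$ suffices when the atoms are $2/n$ apart and $n\geq128$. This band may be far larger than $s$, while counting dimensions only forces $\abs\Lambda$ to be of order $s$. \emph{Can one write down a set of not many more than $s$ frequencies that works for all such targets at once?}

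\subsection*{Random frequencies}
On the grid, $s(\log N)^{O(1)}$ random frequencies recover all $s$-sparse vectors with high probability \cite{CT,RV}; see \cite{BIK} for recent bounds. Off the grid, Tang, Bhaskar, Shah and Recht \cite{TBSR} obtained a similar count for one fixed separated target with random signs. These theorems do not exhibit a good set of frequencies, and they give no efficient way to check a candidate.

\subsection*{Deterministic designs}
To our knowledge, all earlier deterministic choices of Fourier rows with a guarantee for basis pursuit use at least of order $\min(s^2,N)$ rows. Examples are the thin sets of \cite{AIKPS,BDFKK}. The same quadratic barrier appears in the deterministic sparse Fourier transforms that tolerate non-sparse inputs \cite{Iwen,Akavia,LN}. Prony's method needs only $2s$ coefficients, but it is unstable.

More is known when one is free to choose the matrix. Explicit restricted isometries pass the quadratic barrier \cite{BDFKK}, and K\"ummerle and Mixon \cite{KM} recently reached $s^{3/2+o(1)}$ rows, for matrices with slightly more columns than rows. Expander graphs give zero-one matrices with $s^{1+\varepsilon}(\log N)^{O(1/\varepsilon)}$ rows \cite{GUV,BGIKS}. Cheraghchi and Indyk \cite{CI} obtained a bound of this form for the Walsh--Hadamard transform. Their method relies on the many subgroups of $(\Z/2\Z)^d$, whereas a cyclic group of prime order has no nontrivial proper subgroup. None of these constructions selects rows of the cyclic Fourier matrix.

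\subsection*{Results}
For integers $n\geq16$ and $2\leq s\leq n$, put
\begin{equation}\label{Xi}
\Xi=\Xi(s,n)=(\log n)\,\exp\sqrt{\log s\,\log\log n}\,.
\end{equation}
We have $\Xi\leq s^{\varepsilon}(\log n)^{1+1/(4\varepsilon)}$ for every $\varepsilon>0$. Hence, for an absolute constant $C$ and $0<\varepsilon\leq1$,
\[s\,\Xi^C\leq s^{1+\varepsilon}(\log n)^{O(1/\varepsilon)} .\]
In particular $s\,\Xi^C=s^{1+o(1)}$ as soon as $s$ grows faster than every power of $\log n$. We prove three results.
\begin{description}
\item[Separated measures] There is an explicit set of at most $s\,\Xi^C$ frequencies, of modulus at most $1.01\,n$, from which \eqref{BME} recovers \textbf{every} measure with at most $s$ atoms that are $2/n$ apart (Theorem \ref{main}). The factor $1.01$ can be replaced by any constant larger than $1$.
\item[Sparse vectors] For \textbf{every} $N$, there are at most $s\,\Xi(s,N)^C$ explicit rows of the Fourier matrix from which basis pursuit stably recovers all $s$-sparse vectors (Theorem \ref{grid}).
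\item[Fast reconstruction] A deterministic algorithm finds a near-best $s$-term approximation of any vector from its Fourier coefficients in time $s\,\Xi(s,N)^{O(1)}$ (Theorem \ref{fft}).
\end{description}
The factor $\Xi^C$ is larger than the logarithmic factor of random sampling, and we make no attempt to optimize $C$. We do not claim the restricted isometry property.

\subsection*{Analogy with randomness extraction}
All three results come from one statement about products of dilated Fej\'er kernels, Theorem \ref{kernels}. Dilating and then filtering is the usual way of hashing in sparse Fourier algorithms \cite{GGIMS,HIKP}. We combine it with two ideas from the theory of weak random sources. The first is to cut a source into blocks of prescribed entropy and to try all possible cuts, as Saks, Srinivasan and Zhou do \cite{SSZ}. The second is to hash all the blocks with one seed \cite{CG,Zuc}. Projections of fractal measures are analyzed scale by scale in a similar spirit \cite{HS}. Here the source is the binary expansion of an atom. Completing a hashing step with a small incoherent design is familiar from Indyk's work \cite{Ind}.

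\subsection*{Organization}
Section \ref{S1} builds the kernels. Section \ref{S2} uses them to move dual polynomials from the whole band to a sparse set of frequencies. Section \ref{S3} deals with basis pursuit and Section \ref{S4} with the fast algorithm. The proofs are in the appendices.

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line. The distance from $t$ to $\Z$ is $\norm t$. The \emph{spectrum} of a trigonometric polynomial is its set of frequencies, and its \emph{degree} is their largest modulus. We often use Bernstein's inequality $\norm{P'}_\infty\leq2\pi(\deg P)\norm P_\infty$. Running times count arithmetic operations, comparisons, roundings and evaluations of elementary functions at unit cost.

\section{Kernels with bounded overlap}\label{S1}
Given a separated set $S\subset\T$, we look for nonnegative polynomials, one peaking at each point of $S$, whose sum is small everywhere. Their spectra must lie in a small set that does not depend on $S$.

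\subsection{Thin Dirichlet kernels}
For an integer $m\geq1$, set
\[D_m(t)=\frac1m\sum_{l=0}^{m-1}e(lt),\qquad F_m(t)=\abs{D_m(t)}^2=\frac1m\sum_{\abs l<m}\Big(1-\frac{\abs l}m\Big)e(lt).\]
We use the following classical facts:
\begin{equation}\label{fejer}
\begin{gathered}
\abs{D_m(t)}\leq\min\Big(1,\frac1{2m\norm t}\Big),\qquad \sum_{b=0}^{m-1}F_m\Big(t-\frac bm\Big)=1,\\
F_m(t)\geq\frac4{\pi^2}>0.4\quad\text{when }\norm t\leq\frac1{2m}.
\end{gathered}
\end{equation}
The kernel $D_m$ can be imitated with very few frequencies. The next lemma is a continuous variant of the thin sets of \cite{AIKPS}. We write $\E_\omega$ for the average over $\omega\in\{1,\dots,\Omega\}$.

\begin{lemma}[Thin Dirichlet kernels]\label{thin}
Let $n\geq16$ and $0<\eta\leq1$. There is an integer $\Omega\leq(\eta^{-1}\log n)^C$ with the following property. For every $1\leq m\leq4n$ one can compute, in time $(\eta^{-1}\log n)^C$, integers $a_m(1),\dots,a_m(\Omega)$ in $\{0,\dots,m-1\}$ such that
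\[\widetilde D_{m,\eta}(t):=\E_\omega\,e(a_m(\omega)t)\qquad\text{satisfies}\qquad\norm{\widetilde D_{m,\eta}-D_m}_\infty\leq\eta .\]
\end{lemma}
\begin{proof}
See \ref{pthin}.
\end{proof}

\subsection{Products of dilated Fej\'er kernels}\label{schemes}
Fix integers $n\geq16$, $2\leq s\leq n$ and $T\geq1$ with $2^T\leq2n$. Let $M$ be the least power of two that is at least $\exp\sqrt{\log s\log\log n}$. Put $r=\lceil\log s/\log M\rceil$, and define $\tau_0$ by $2^{\tau_0}=2M$. Then
\begin{equation}\label{sizes}
2\leq M\leq2\,\Xi,\qquad s\leq M^r\leq sM,\qquad(\log n)^r\leq\Xi .
\end{equation}
Take the lists $a_m(\cdot)$ of Lemma \ref{thin} with $\eta=1/M$.

\begin{definition}[Scheme]
A scheme $h$ consists of an index $\omega\in\{1,\dots,\Omega\}$ and of integers $\tau_1<\dots<\tau_q$ in $(\tau_0,T]$, where $0\leq q\leq r$. Its dilations are
\[a_j=a_{m_j}(\omega),\qquad m_j=2^{\tau_j-\tau_0},\qquad j=1,\dots,q .\]
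Its kernel and its frequency set are
\[K_h(t)=\prod_{j=1}^qF_M(a_jt),\qquad\Gamma_h=\Big\{\sum_{j=1}^ql_ja_j\ :\ l_j\in\Z,\ \abs{l_j}<M\Big\}.\]
The set of all schemes is $\Hs$, and $\Gamma=\bigcup_{h\in\Hs}\Gamma_h$.
\end{definition}
\noindent We have $0\leq K_h\leq K_h(0)=1$, and the spectrum of $K_h$ lies in $\Gamma_h$. The elements of $\Gamma_h$ have modulus at most $\sum_jMm_j=\sum_j2^{\tau_j-1}<2^T$. Moreover $\abs\Hs\leq(T+1)^r\Omega$ and $\abs{\Gamma_h}\leq(2M)^r$. So \eqref{sizes} gives
\begin{equation}\label{Gamma}
\abs\Hs\leq\Xi^C,\qquad\abs\Gamma\leq s\,\Xi^C,
\end{equation}
and $\Gamma$ can be listed in time $s\,\Xi^C$.

\begin{theorem}[Bounded overlap]\label{kernels}
There is an explicit number $1\leq L\leq\Xi^C$ with the following property. Let $S\subset\T$ have at most $s$ points, and at most one point in each arc $[b2^{-T},(b+1)2^{-T})$, $b\in\Z$. Then one can compute, in time $s\,\Xi^C$, a scheme $h(x)$ for each $x\in S$ such that
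\begin{equation}\label{overlap1}
\sum_{x\in S:\,h(x)=h}\ \prod_{j=1}^qF_M(u_j-a_jx)\leq\frac L{\abs\Hs}\qquad\text{for all }h\in\Hs\text{ and }u\in\T^q .
\end{equation}
In particular,
\begin{equation}\label{overlap2}
\sum_{x\in S}K_{h(x)}(t-x)\leq L\qquad\text{for all }t\in\T .
\end{equation}
\end{theorem}
\begin{proof}
See \ref{pkernels}.
\end{proof}

\subsection{Where does the saving come from?}
A single factor $F_M(at)$ with $M$ of order $s$ separates most atoms when $a$ is random. The usual proof needs a collision probability of order $1/s$, hence about $s$ dilations, each of which costs $s$ frequencies. In a scheme, the $j$-th factor only has to separate the fewer than $2M$ clusters into which one cluster of the previous scale splits. This takes $(M\log n)^{O(1)}$ dilations. The same index $\omega$ serves all the factors, so this price is paid once.

\section{Exact reconstruction of separated measures}\label{S2}
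\subsection{An approximation problem}
Near any $s$ points, a bounded polynomial of degree $n$ can be imitated by a polynomial with a fixed sparse spectrum, at almost no cost in supremum norm. No separation is needed for this.

\begin{theorem}[Sparse approximation]\label{approx}
Let $n\geq16$, $2\leq s\leq n$ and $0<\delta\leq1$. One can compute, in time $s(\Xi/\delta)^C$, a set of integers
\[\Lambda(s,n,\delta)\subset[-(1+\delta)n,(1+\delta)n],\qquad\abs{\Lambda(s,n,\delta)}\leq s\,(\Xi/\delta)^C,\]
with the following property. For every $S\subset\T$ with $\abs S\leq s$, there is a trigonometric polynomial $W$ of degree at most $\delta n$ such that
\begin{enumerate}[$(i)$]
\item $0\leq W\leq1$ on $\T$, and $W\geq1-\delta$ on $S$;
\item for every $P$ of degree at most $n$, some $Q$ with spectrum in $\Lambda(s,n,\delta)$ satisfies $\norm{Q-WP}_\infty\leq\delta\norm P_\infty$.
\end{enumerate}
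\end{theorem}
\begin{proof}
See \ref{papprox}.
\end{proof}

\subsection{Transfer of dual polynomials}
Exact reconstruction is certified by the dual polynomials of \cite[Lemma 1.1]{dCG}. We need their quantitative form. For a nonempty finite set $S\subset\T$, put
\[\rho(t)=\min\big(1,\ n^2\dist(t,S)^2\big).\]

\begin{definition}[Resolved set]
Let $0<\kappa\leq1$. The set $S$ is $(n,\kappa)$-resolved if, for every family $(v_x)_{x\in S}$ of complex numbers of modulus one, there is a trigonometric polynomial $P$ of degree at most $n$ with $P(x)=v_x$ on $S$ and $\abs P\leq1-\kappa\rho$ on $\T$.
\end{definition}

\begin{theorem}[Transfer]\label{transfer}
There is an absolute constant $c>0$ for which the following holds. Let $S$ be $(n,\kappa)$-resolved with $\abs S\leq s$, and let $\Lambda=\Lambda(s,n,\delta)$ with $\delta\leq c\kappa^2$.
\begin{enumerate}[$(i)$]
\item For every family $(v_x)_{x\in S}$ of modulus one, there is $Q$ with spectrum in $\Lambda$ such that $Q(x)=v_x$ on $S$ and $\abs Q\leq1-\kappa\rho/2$ on $\T$.
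\item Let $\sigma$ be supported in $S$, let $\norm\mu_{TV}\leq\norm\sigma_{TV}$, and put $\epsilon^2=\sum_{k\in\Lambda}\abs{c_k(\mu-\sigma)}^2$. Then
\[\int\rho\dd\abs\mu\leq\frac{2\epsilon}\kappa,\qquad\max_{\abs k\leq n}\abs{c_k(\mu-\sigma)}\leq\frac{C\epsilon}{\kappa^2}.\]
\item Every measure $\sigma$ supported in $S$ is the unique solution of \eqref{BME}.
\end{enumerate}
\end{theorem}
\begin{proof}
See \ref{ptransfer}.
\end{proof}

\subsection{The main theorem}
We use one published result, due to Cand\`es and Fernandez-Granda; see \cite[Section 2]{CF14} and \cite[Lemma 2.4]{CF13}. \emph{There are absolute constants $C_a,C_b>0$ with the following property. Let $n\geq128$, and let the points of $S\subset\T$ be at mutual distance at least $2/n$. Then every family of modulus one on $S$ is interpolated by a polynomial $P$ of degree at most $n$ such that $\abs{P(t)}\leq1-C_an^2\dist(t,S)^2$ when $\dist(t,S)\leq0.16/n$, and $\abs{P(t)}\leq1-C_b$ otherwise.} Such a set is therefore $(n,\kappa_0)$-resolved, with $\kappa_0=\min(C_a,C_b,1)$.

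\begin{theorem}[Deterministic frequencies]\label{main}
Let $n\geq128$, $2\leq s\leq n$ and $0<\delta\leq1$. A deterministic algorithm lists, in time $s(\Xi/\delta)^C$, a set $\Lambda$ of at most $s(\Xi/\delta)^C$ integers of modulus at most $(1+\delta)n$ with the following property. \textbf{Every} complex measure on $\T$ with at most $s$ atoms, at mutual distance at least $2/n$, is the \textbf{unique} solution of \eqref{BME}. The stability bounds of Theorem \ref{transfer} hold with $\kappa=\kappa_0$.
\end{theorem}
\begin{proof}
Take $\Lambda=\Lambda(s,n,\min(\delta,c\kappa_0^2))$ and apply Theorem \ref{transfer}.
\end{proof}

\noindent The constant $2$ enters only through the cited result. Any smaller separation that is shown to give resolved sets passes to $\Lambda$ in the same way.

\subsubsection*{The cosine family}
The theorem applies to the cosine moments considered in \cite{dCG}.

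\begin{cor}
Let $n\geq128$ and $2\leq s\leq n/2$. There is an explicit set of at most $s\,\Xi^C$ functions $\cos(k\pi x)$, with $0\leq k\leq1.01\,n$, from whose moments total variation minimization recovers every signed measure on $[0,1]$ that has at most $s$ atoms, lying in $[2/n,1-2/n]$ at mutual distance at least $4/n$.
\end{cor}
\begin{proof}
Send a measure on $[0,1]$ to the average of its images under $x\mapsto\pm x/2\in\T$. This map is injective, preserves the total variation norm, and turns the $k$-th cosine moment into $c_{\pm k}$. The image of the target has at most $2s$ atoms, which are $2/n$ apart. Apply Theorem \ref{main}.
\end{proof}

\section{Deterministic Fourier matrices for compressed sensing}\label{S3}
Let $N\geq16$ and $2\leq s\leq N$. We identify a vector $f\in\C^N$ with a measure on the grid $\G$, so that $(c_k(f))_{k\in\Z/N\Z}$ is its discrete Fourier transform. We write $f_S$ for the restriction of $f$ to $S$, and $E_s(f)$ for the $\ell_1$-distance from $f$ to the $s$-sparse vectors.

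In this section and the next, $\Xi=\Xi(s,N)$. We use Section \ref{schemes} with $n=N$ and $N\leq2^T<2N$. Theorem \ref{kernels} then applies to every $S\subset\G$ with at most $s$ points.

\subsection{The nullspace property}
\begin{lemma}[Estimation on a known set]\label{estimate}
Let $\Psi$ be a trigonometric polynomial with $\Psi(0)=1$ and $\abs\Psi\leq\eta$ on $\G\setminus\{0\}$. Let $S\subset\G$ with $\abs S\leq s$, and put $\Phi_x(t)=K_{h(x)}(t-x)\Psi(t-x)$ for $x\in S$. Then
\[\sum_{x\in S}\Big\lvert\int\Phi_x\dd z-z_x\Big\rvert\leq\eta L\norm z_1\qquad\text{for all }z\in\C^N .\]
\end{lemma}
\begin{proof}
The term of index $x$ is at most $\eta\sum_{t\in\G}K_{h(x)}(t-x)\abs{z_t}$. Sum over $x$ and use \eqref{overlap2}.
\end{proof}
\noindent Since $D_N$ vanishes on $\G\setminus\{0\}$, one may take $\Psi=\widetilde D_{N,\eta}$. If the Fourier coefficients of $z$ vanish on the sum of $\Gamma$ and the spectrum of $\Psi$, the lemma reads $\norm{z_S}_1\leq\eta L\norm z_1$. This is the nullspace property when $\eta L<1/2$.

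\subsection{Stable recovery by basis pursuit}
\begin{theorem}[Deterministic Fourier rows]\label{grid}
\begin{enumerate}[$(i)$]
\item One can compute, in time $s\,\Xi^C$, a set $\Lambda\subset\Z/N\Z$ with $\abs\Lambda\leq s\,\Xi^C$ such that, for all $f,f^\star\in\C^N$ with $\norm{f^\star}_1\leq\norm f_1$,
\[\norm{f^\star-f}_1\leq4E_s(f)+5\Big(\sum_{k\in\Lambda}\abs{c_k(f^\star-f)}^2\Big)^{1/2}.\]
In particular, basis pursuit recovers \textbf{all} $s$-sparse vectors from these rows.
\item In deterministic time $N^C$, the set $\Lambda$ can be enlarged, keeping $\abs\Lambda\leq s\,\Xi^C$, so that $\norm z_2\leq\norm z_1/\sqrt s$ whenever $c_k(z)=0$ on $\Lambda$. Every solution $f^\star$ of basis pursuit with exact data then satisfies $\norm{f^\star-f}_2\leq4E_s(f)/\sqrt s$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \ref{pgrid}.
\end{proof}

\begin{remark}
For random rows, the restricted isometry property gives the inequality in $(i)$ with a noise term smaller by a factor of order $\sqrt{\abs\Lambda/s}$. The loss in robustness is thus at most $\Xi^C$.
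\end{remark}

\section{A deterministic sparse Fourier transform}\label{S4}
Basis pursuit has $N$ unknowns. The kernels of Section \ref{S1} also give a decoder whose cost is comparable to the number of observations.

\subsection{Finding the dominant entries}
We need a subroutine whose cost is allowed to be any fixed power of the accuracy. Results of this kind are known \cite{Iwen,Akavia,LN}. We include a short proof, which follows the binary search of \cite{Akavia}.

\begin{lemma}[Dominant entries]\label{heavy}
Let $0<\theta\leq1$. There are an explicit set $\Theta$ of at most $(\theta^{-1}\log N)^C$ frequencies and a deterministic algorithm with the following property. Given $(c_k(y))_{k\in\Theta}$, where $y\in\C^N$, it returns in time $(\theta^{-1}\log N)^C$ a list of at most $\lceil10/\theta\rceil$ points of $\G$ containing every $x$ with $\abs{y_x}>\theta\norm y_1$.
\end{lemma}
\begin{proof}
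See \ref{pheavy}.
\end{proof}

\subsection{The algorithm}
We do not know which schemes suit the target, so we try them all in order to collect candidate positions. Once the candidates are known, Theorem \ref{kernels} computes schemes that suit \emph{them}, and Lemma \ref{estimate} estimates their weights. We then keep the $s$ largest entries and repeat on the residual, as in \cite{BIR,CI}.

\begin{theorem}[Sparse Fourier transform]\label{fft}
For every $A\geq1$ there are a constant $C_A$ and a deterministic algorithm with the following property. Given $N$, $s$ and access to the Fourier coefficients of a vector $f\in\C^N$, it reads at most $s\,\Xi^C$ of them, at frequencies depending only on $N$ and $s$. It runs in time $s\,\Xi^{C_A}$ and returns an $s$-sparse vector $g$ with
\[\norm{f-g}_1\leq4E_s(f)+N^{-A}\norm f_1 .\]
\end{theorem}
\begin{proof}
See \ref{pfft}.
\end{proof}

\appendix
\section{Proofs of Section \ref{S1}}

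\subsection{Proof of Lemma \ref{thin}}\label{pthin}
Let $Y\geq64$ be an integer. We first build a random integer $a\in\{0,\dots,m-1\}$, taking at most $2Y^4$ values, such that
\begin{equation}\label{law}
\abs{\E\,e(at)-D_m(t)}\leq CY^{-1/2}\log n\qquad\text{for all }\abs t\leq1/2 .
\end{equation}
If $m\leq Y^3$, take $a$ uniform. Otherwise put $m'=m-Y^2\geq m/2$. Draw a prime $p$ uniformly in $(Y,2Y]$. Then draw $l$ uniformly in $\{0,\dots,p-1\}$ and, independently, $l'$ uniformly in $\{0,\dots,Y^2-1\}$. Set
\[a=l\,b_p+l',\qquad b_p=\lfloor m'/p\rfloor .\]
Then $0\leq a<m$ and $\E\,e(at)=D_{Y^2}(t)\,\E_pD_p(b_pt)$.

Suppose first that $\abs t\leq\sqrt Y/m$. Realize $l$ as $\lfloor p\xi\rfloor$, with $\xi$ uniform in $[0,1)$. The integer $\lfloor m\xi\rfloor$ is uniform in $\{0,\dots,m-1\}$, and
\[\big\lvert a-\lfloor m\xi\rfloor\big\rvert\leq b_p+\abs{pb_p-m}+Y^2+1\leq Cm/Y .\]
So the left side of \eqref{law} is at most $C\abs tm/Y\leq CY^{-1/2}$.

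For the other values of $t$ we have $\abs{D_m(t)}\leq Y^{-1/2}$, and it is enough to bound $\E\,e(at)$. If $\abs t\geq1/Y$, then $\abs{D_{Y^2}(t)}\leq1/Y$ and we are done.

There remains the range $\sqrt Y/m<\abs t<1/Y$. By \eqref{fejer}, $\abs{D_p(b_pt)}\leq2Y^{-1/2}$ unless $pb_pt$ is within $\sqrt Y/4$ of a multiple $k$ of $p$. In that case, since $\abs{pb_pt-m't}<2$, we have
\[\abs{k-m't}<\sqrt Y/2<\abs{m't}.\]
At most $\sqrt Y+1$ integers $k$ satisfy this inequality, and they all have $0<\abs k\leq m$. Each has at most $\log m/\log Y$ prime factors larger than $Y$. By Chebyshev's estimate, $(Y,2Y]$ contains at least $cY/\log Y$ primes. The exceptional primes thus have probability at most $CY^{-1/2}\log n$, and \eqref{law} follows.

Choose $Y$ of order $(\eta^{-1}\log n)^2$, so that the right side of \eqref{law} is at most $\eta/2$. Put $\Omega=\lceil4Y^4/\eta\rceil$. Round the probabilities of the values of $a$ up or down to multiples of $1/\Omega$, keeping their sum equal to one. This changes $\E\,e(at)$ by at most $2Y^4/\Omega\leq\eta/2$. Listing the values with the resulting multiplicities gives $a_m(1),\dots,a_m(\Omega)$.\hfill$\square$

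\subsection{Proof of Theorem \ref{kernels}}\label{pkernels}
An arc of \emph{level} $\tau$ is an arc $[b2^{-\tau},(b+1)2^{-\tau})$ with $b\in\Z$. Let $I_\tau(x)$ be the arc of level $\tau$ that contains $x$, and let $x_J$ be the left endpoint of an arc $J$.

\subsubsection*{Step 1: the levels}
For $x\in S$ and $\tau\geq\tau_0$, put
\[d_x(\tau)=\big\lceil\log_M\abs{S\cap I_\tau(x)}\big\rceil\in\{0,\dots,r\}.\]
This is nonincreasing in $\tau$, and it vanishes for $\tau\geq T$. Let $\tau_1<\dots<\tau_q$ be the levels $\tau>\tau_0$ at which $d_x(\tau)<d_x(\tau-1)$. There are at most $r$ of them, and they are at most $T$. They will be the levels of $h(x)$.

Fix such a sequence, and let $S'$ be the set of points of $S$ that produce it. For $1\leq j\leq q$, the \emph{children} of an arc $I$ of level $\tau_{j-1}$ are the arcs of level $\tau_j$ that lie in $I$ and meet $S'$.

We claim that $I$ has fewer than $2M$ children. Let $x\in S'\cap I$. The integer $d=d_x(\tau_{j-1})$ depends only on $I$, and it equals $d_x(\tau_j-1)$. Hence $\abs{S\cap I}\leq M^d$, whereas $\abs{S\cap I_{\tau_j-1}(x)}>M^{d-1}$. So fewer than $M$ arcs of level $\tau_j-1$ meet $S'\cap I$, and the claim follows.

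Note also that $d_x(\tau_q)=0$ on $S'$. Each point of $S'$ is thus alone in its arc of level $\tau_q$.

\subsubsection*{Step 2: the index}
For a child $J$ of an arc $I$ of level $\tau_{j-1}$, define the \emph{load}
\[\lambda_\omega(J)=\sum_{J'\text{ child of }I}F_M\big(a_{m_j}(\omega)(x_J-x_{J'})\big).\]
If $J'\neq J$, then $w=x_J-x_{J'}$ equals $i2^{-\tau_j}$ for a nonzero integer $i$, and $\abs w<2^{-\tau_0}=1/(2M)$. For $1\leq l<M$ we therefore have $\norm{lw}=l\abs w$, and \eqref{fejer} gives
\[\abs{D_{m_j}(lw)}\leq\frac1{2m_jl\abs w}=\frac M{l\abs i}.\]
Expanding $F_M$ and using Lemma \ref{thin} with $\eta=1/M$, we get
\[\E_\omega F_M(a_{m_j}(\omega)w)\leq\frac1M+\frac2M\sum_{l=1}^{M-1}\Big(\frac1M+\frac M{l\abs i}\Big)\leq\frac3M+\frac{2(1+\log M)}{\abs i}.\]
There are fewer than $2M$ children, and each value of $\abs i$ occurs at most twice. Hence $\E_\omega\lambda_\omega(J)\leq7+4(1+\log M)^2$.

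For $x\in S'$, choose an index $\omega$ that minimizes $\sum_{j=1}^q\lambda_\omega(I_{\tau_j}(x))$. This completes the definition of $h(x)$. The minimum is at most the average, so
\begin{equation}\label{load}
\lambda_\omega(I_{\tau_j}(x))\leq\lambda:=r\big(7+4(1+\log M)^2\big),\qquad j=1,\dots,q .
\end{equation}

\subsubsection*{Step 3: the overlap}
Fix $h\in\Hs$ and $u\in\T^q$, and let $S_h=\{x\in S:h(x)=h\}$. For an arc $J$ of level $\tau_j$, put $\varphi_j(J)=\sup_{x\in J}F_M(u_j-a_jx)$.

Consider the children $J$ of a fixed arc of level $\tau_{j-1}$, and keep only those that meet $S_h$. By \eqref{load} and the lower bound in \eqref{fejer}, any arc of length $1/(2M)$ contains $a_jx_J$ for at most $3\lambda$ of them. Moreover, for $x\in J$,
\[\norm{a_jx-a_jx_J}\leq m_j2^{-\tau_j}=1/(2M).\]
Cut $\T$ into $2M$ equal arcs, starting at $u_j$. Since $F_M(t)\leq\min(1,(2M\norm t)^{-2})$, we obtain
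\[\sum_J\varphi_j(J)\leq3\lambda\cdot2\Big(2+\sum_{i\geq1}i^{-2}\Big)\leq24\lambda .\]

The left side of \eqref{overlap1} is at most $\sum_{x\in S_h}\prod_j\varphi_j(I_{\tau_j}(x))$. Each $x\in S_h$ is determined by its arc of level $\tau_q$. We sum over the children at level $\tau_q$, then at level $\tau_{q-1}$, and so on, and finally over the $2M$ arcs of level $\tau_0$. The result is at most $2M(24\lambda)^r$. So \eqref{overlap1} holds with
\[L=2M(24\lambda)^r\abs\Hs .\]
Since $24\lambda\leq(\log n)^C$, the bounds \eqref{sizes} and \eqref{Gamma} give $L\leq\Xi^C$. Taking $u_j=a_jt$ and summing over $h$ gives \eqref{overlap2}.

\subsubsection*{Last step: the cost}
After sorting $S$, the levels and the lists of children are found in time $s(\log n)^C$. The choice of $\omega$ takes at most $2Mr\Omega$ evaluations of $F_M$ for each point.\hfill$\square$

\section{Proofs of Section \ref{S2}}

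\subsection{Proof of Theorem \ref{approx}}\label{papprox}
If $n\leq512\,\delta^{-2}$, take $\Lambda=\{-n,\dots,n\}$, $W=1$ and $Q=P$. Otherwise choose powers of two $B$ and $V$ with
\[\delta n/4<B\leq\delta n/2,\qquad32/\delta\leq V<64/\delta .\]
Then $B\geq2V$. We use the schemes of Section \ref{schemes} with $2^T=B/V$.

Put $n'=n+B$, $m=2n'+1\leq4n$ and $\eta=\delta^2/(96VL)$. Consider the Dirichlet kernel of degree $n'$ and its thin version,
\[\Delta(t)=m\,e(-n't)D_m(t),\qquad\widetilde\Delta(t)=m\,e(-n't)\widetilde D_{m,\eta}(t).\]
Define $\Lambda(s,n,\delta)$ as the sum of $\Gamma$ and the spectrum of $\widetilde\Delta$. Its elements have modulus at most $n+B+2^T\leq(1+\delta)n$. The bounds on its size and on the running time follow from \eqref{Gamma} and Lemma \ref{thin}.

\subsubsection*{Step 1: the window}
Let $X$ be the set of points $b/B$, $b\in\Z/B\Z$, within distance $V/B$ of $S$. Put
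\[W(t)=\sum_{y\in X}F_B(t-y).\]
Its degree is less than $B$, and $0\leq W\leq1$ by \eqref{fejer}. For every $t$,
\begin{equation}\label{tail}
\sum_{b:\ \norm{t-b/B}>V/B}F_B(t-b/B)\leq2\sum_{i\geq V}\frac1{4i^2}\leq\frac1V .
\end{equation}
This proves $(i)$.

Each point of $S$ contributes at most $2V+1$ consecutive values of $b$. Sorting them modulo $V$, we split $X$ into $3V$ sets, each having at most $s$ points at mutual distance at least $2^{-T}$. Theorem \ref{kernels}, applied to each of these sets, gives schemes $h(y)$ with
\begin{equation}\label{3VL}
\sum_{y\in X}K_{h(y)}(t-y)\leq3VL\qquad\text{for all }t .
\end{equation}

\subsubsection*{Step 2: the polynomial}
We may assume that $\norm P_\infty=1$. For $y\in X$, the polynomial $P_y=P\,F_B(\cdot-y)$ has degree at most $n'$, and its norm in $L^1(\T)$ is at most $1/B$. Thus $P_y*\Delta=P_y$, and
\begin{equation}\label{local}
\norm{P_y*\widetilde\Delta-P_y}_\infty\leq m\eta/B\leq16\eta/\delta .
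\end{equation}
Put
\[Q(t)=\sum_{y\in X}(P_y*\widetilde\Delta)(t)\,K_{h(y)}(t-y).\]
Its spectrum lies in $\Lambda(s,n,\delta)$. Since $WP=\sum_yP_y$, the bounds \eqref{3VL} and \eqref{local} give
\[\abs{Q(t)-W(t)P(t)}\leq\frac\delta2+\sum_{y\in X}F_B(t-y)\big(1-K_{h(y)}(t-y)\big).\]
Each $K_h$ attains its maximum $1$ at the origin and has degree at most $B/V$. Bernstein's inequality yields $1-K_h(u)\leq2\pi^2(B/V)^2\norm u^2$. With \eqref{fejer}, every term of the last sum is therefore at most $5/V^2$. We use this bound for the at most $3V$ points $y$ within $V/B$ of $t$, and \eqref{tail} for the others. The sum is at most $16/V\leq\delta/2$, which proves $(ii)$.\hfill$\square$

\subsection{Proof of Theorem \ref{transfer}}\label{ptransfer}
The \emph{jet} of a trigonometric polynomial $R$ is
\[\J R=\big(R(x),\,R'(x)/n\big)_{x\in S}\in\C^S\times\C^S,\]
and we give this space the supremum norm. Let $W$ be the polynomial that Theorem \ref{approx} attaches to $S$.

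\subsubsection*{Step 1: jets in the whole band}
We show that every $\zeta\in\C^S\times\C^S$ is the jet of some $R$ of degree at most $n$ with $\norm R_\infty\leq9\norm\zeta_\infty/\kappa$.

For $v\in\{\pm1\}^S$, let $P_v$ be the real part of the polynomial given by the definition of a resolved set. It still interpolates $v$ and satisfies $\abs{P_v}\leq1-\kappa\rho$. Hence $P_v'(x)=0$ and $-v_xP_v''(x)\geq2\kappa n^2$ on $S$. Convex combinations of the $P_v$ realize all the jets $(\alpha,0)$ with $\alpha\in[-1,1]^S$.

The polynomial $-P_v'/(2\kappa n)$ has norm at most $\pi/\kappa$. Its jet is $(0,\beta^v)$, with $v_x\beta^v_x\geq1$ for all $x$. For any $\phi\in\R^S$, choosing $v$ with the signs of $\phi$ gives $\langle\phi,\beta^v\rangle\geq\norm\phi_1$. By separation, the convex hull of the $\beta^v$ contains $[-1,1]^S$.

Treating real and imaginary parts separately, we obtain the claim with the constant $2(1+\pi/\kappa)\leq9/\kappa$.

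\subsubsection*{Step 2: jets with spectrum in $\Lambda$}
Let $R$ have degree at most $n$, and let $R_1$ be the approximation of $WR$ given by Theorem \ref{approx}. Then $\norm{R_1}_\infty\leq2\norm R_\infty$. Write
\[R_1-R=(R_1-WR)-(1-W)R .\]
The first term has degree at most $2n$ and norm at most $\delta\norm R_\infty$. In the second term, $0\leq1-W\leq\delta$ on $S$, and $\norm{W'}_\infty\leq2\pi\delta n$. Bernstein's inequality gives
\begin{equation}\label{jets}
\norm{\J R_1-\J R}_\infty\leq8\pi\delta\norm R_\infty .
\end{equation}
Take $c$ small enough that $72\pi\delta/\kappa\leq1/2$. By Step 1 and \eqref{jets}, every $\zeta$ is within $\norm\zeta_\infty/2$ of the jet of a polynomial with spectrum in $\Lambda$ and norm at most $18\norm\zeta_\infty/\kappa$. Iterating on the remainder and summing a geometric series, we find that
\begin{equation}\label{onto}
\text{every $\zeta$ equals $\J H$ for some $H$ with spectrum in $\Lambda$ and }\norm H_\infty\leq\frac{36}\kappa\norm\zeta_\infty .
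\end{equation}

\subsubsection*{Step 3: proof of $(i)$}
Let $P$ have degree at most $n$, interpolate $v$, and satisfy $\abs P\leq1-\kappa\rho$. Let $P_1$ be the approximation of $WP$. By \eqref{jets} and \eqref{onto}, we can add to $P_1$ a polynomial of norm at most $C\delta/\kappa$ so as to obtain $Q$, with spectrum in $\Lambda$, such that
\[\J Q=\J P,\qquad\norm{Q-WP}_\infty\leq C\delta/\kappa .\]
If $\dist(t,S)\geq1/n$, then $\rho(t)=1$ and $\abs{Q(t)}\leq1-\kappa+C\delta/\kappa$.

Now consider the points within $1/n$ of $S$. There we have $0\leq1-W\leq C\delta$, $\abs{W'}\leq C\delta n$ and $\abs{W''}\leq C\delta n^2$. So the second derivative of
\[Q-P=(Q-WP)-(1-W)P\]
has modulus at most $C\delta n^2/\kappa$ there. Since $Q-P$ has zero jet, Taylor's formula at the nearest point of $S$ gives $\abs{Q-P}\leq C\delta\rho/\kappa$.

In both cases $\abs Q\leq1-(\kappa-C\delta/\kappa)\rho$. This proves $(i)$ when $c$ is small enough.

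\subsubsection*{Last step: proof of $(ii)$ and $(iii)$}
If $H$ has spectrum in $\Lambda$, Parseval's identity and the Cauchy--Schwarz inequality give $\abs{\int H\dd(\mu-\sigma)}\leq\epsilon\norm H_\infty$. Take $Q$ from $(i)$, with $v_x\sigma(\{x\})=\abs{\sigma(\{x\})}$. Then
\[\norm\sigma_{TV}=\int Q\dd\sigma\leq\int\abs Q\dd\abs\mu+\epsilon\leq\norm\mu_{TV}-\frac\kappa2\int\rho\dd\abs\mu+\epsilon ,\]
which is the first bound of $(ii)$.

For $\abs k\leq n$, use \eqref{onto} to find $H$ with the same jet as $e(k\,\cdot)$ and with $\norm H_\infty\leq C/\kappa$. Bernstein's inequality and Taylor's formula give $\abs{e(kt)-H(t)}\leq C\rho(t)/\kappa$ on $\T$. Hence
\[\abs{c_k(\mu-\sigma)}\leq\epsilon\norm H_\infty+\frac C\kappa\int\rho\dd\abs\mu\leq\frac{C\epsilon}{\kappa^2}.\]

Finally, let $\mu$ be feasible in \eqref{BME} with $\norm\mu_{TV}\leq\norm\sigma_{TV}$. Then $\epsilon=0$, so $\mu$ is supported in $S$. By \eqref{onto}, the polynomials with spectrum in $\Lambda$ take arbitrary values on $S$. Therefore $\mu=\sigma$.\hfill$\square$

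\section{Proofs of Section \ref{S3}}

\subsection{Proof of Theorem \ref{grid}}\label{pgrid}
$(i)$ Take $\Psi=\widetilde D_{N,\eta}$ with $\eta=1/(4L)$. Let $\Lambda$ be the sum of $\Gamma$ and the spectrum of $\Psi$, reduced modulo $N$. The bounds on the size and the time follow from \eqref{Gamma} and Lemma \ref{thin}.

Put $z=f^\star-f$ and $\epsilon^2=\sum_{k\in\Lambda}\abs{c_k(z)}^2$. Let $S$ carry the $s$ largest entries of $f$. Set $Q=\sum_{x\in S}v_x\Phi_x$, where $\abs{v_x}=1$ and $v_xz_x=\abs{z_x}$. Lemma \ref{estimate}, applied to Dirac masses, shows that $\abs Q\leq5/4$ on $\G$. Parseval's identity on $\G$ then gives $\abs{\int Q\dd z}\leq5\epsilon/4$. Applying Lemma \ref{estimate} to $z$, we get
\[\norm{z_S}_1\leq\tfrac14\norm z_1+\tfrac54\epsilon .\]
On the other hand,
\[\norm f_1\geq\norm{f+z}_1\geq\norm{f_S}_1-\norm{z_S}_1+\norm{z_{S^c}}_1-E_s(f),\]
so $\norm z_1\leq2\norm{z_S}_1+2E_s(f)$. The two inequalities give $\norm z_1\leq4E_s(f)+5\epsilon$.

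$(ii)$ For $0<\eta\leq1$, there is a list of $O(\eta^{-2}\log N)$ frequencies whose average character $\Psi$ satisfies $\abs\Psi\leq\eta$ on $\G\setminus\{0\}$. This follows from Hoeffding's inequality for fewer than $2N$ real sums. The method of conditional expectations \cite{Rag} finds such a list in deterministic time polynomial in $N/\eta$.

Let $2^I\leq s<2^{I+1}$. For $0\leq i\leq I$, let $\Gamma_i$ and $L_i$ be the objects of Section \ref{S1} for the sparsity $\max(2,2^i)$. Take such a polynomial $\Psi_i$ with
\[\eta_i=\frac1{(I+2)L_i}\sqrt{\frac{2^i}s},\]
and add to $\Lambda$ the sum of $\Gamma_i$ and the spectrum of $\Psi_i$. In all, this adds at most $\sum_i2^i\,\Xi^C\eta_i^{-2}\leq s\,\Xi^C$ frequencies.

Suppose that $c_k(z)=0$ on the enlarged set and that $\norm z_1=1$. Let $z_1^*\geq z_2^*\geq\cdots$ be the moduli of the entries of $z$. Lemma \ref{estimate}, applied to the $2^i$ largest entries, gives
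\[z^*_{2^i}\leq\frac{\eta_iL_i}{2^i}=\frac1{(I+2)\sqrt{2^is}}.\]
Consequently
\[\norm z_2^2\leq\sum_{i<I}2^i(z^*_{2^i})^2+z^*_{2^I}\leq\frac I{(I+2)^2s}+\frac{\sqrt2}{(I+2)s}\leq\frac1s .\]
The last assertion follows from this bound and from $(i)$.\hfill$\square$

\section{Proofs of Section \ref{S4}}

\subsection{Proof of Lemma \ref{heavy}}\label{pheavy}
Use the lists of Lemma \ref{thin} with $\eta=\theta/30$. For an arc $I$ of level $\tau$, where $1\leq\tau\leq T$, put $m=2^{\tau-1}$ and
\[\phi_I(t)=\abs{\widetilde D_{m,\eta}(t-x_I)}^2 .\]
Then $0\leq\phi_I\leq1$ and $\abs{\phi_I-F_m(\cdot-x_I)}\leq2\eta$. The \emph{score} of $I$ is $\max_\omega\abs{c_{a_N(\omega)}(\phi_Iy)}$. All scores can be computed from the coefficients of $y$ at the frequencies $a_N(\omega)+a_m(\omega')-a_m(\omega'')$. These form the set $\Theta$, which has at most $T\Omega^3$ elements.

By homogeneity we may assume that $\norm y_1=1$. If $I$ contains a point $x$ with $\abs{y_x}>\theta$, its score is at least
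\[\Big\lvert\int\widetilde D_{N,\eta}(t-x)\phi_I(t)\dd y(t)\Big\rvert\geq\phi_I(x)\abs{y_x}-\eta\geq0.4\,\theta-3\eta=0.3\,\theta .\]
Conversely, the score of any arc $I$ is at most $\int F_m(t-x_I)\dd\abs y(t)+2\eta$. By \eqref{fejer}, these integrals sum to $2$ over the arcs of one level. So at most $10/\theta$ arcs of each level have score at least $0.3\,\theta$.

The algorithm starts from the whole circle. At each level it halves the current arcs and keeps the $\lceil10/\theta\rceil$ halves of highest score, or all of them if there are fewer. An arc containing a dominant entry is never discarded. At level $T$ each arc contains at most one point of $\G$, and the algorithm returns these points.\hfill$\square$

\subsection{Proof of Theorem \ref{fft}}\label{pfft}
Put $\nu=cN^{-A}$, with $c$ small. For a scheme with dilations $a=(a_1,\dots,a_q)$, the letter $l$ denotes a vector of $\Z^q$ with entries of modulus less than $M$. We write $\beta_l=\prod_jM^{-1}(1-\abs{l_j}/M)$, so that $\sum_l\beta_l=1$.

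\subsubsection*{Step 1: the frequencies}
Let $M,r,\Hs,\Gamma,L$ be the objects of Section \ref{S1} for the sparsity $\min(2s,N)$. Put $\theta=1/(16\cdot7^rL)$, and let $\Theta$ be given by Lemma \ref{heavy}. Put
\[s'=\min\big(N,\ \abs\Hs M^r\lceil10/\theta\rceil\big)\leq s\,\Xi^C .\]
Since $\log\log N\leq\log\Xi$, the definition \eqref{Xi} gives $\Xi(s',N)\leq\Xi^C$. Let $\Hs',\Gamma',L'$ be the objects of Section \ref{S1} for the sparsity $s'$, and let $\Psi=\widetilde D_{N,\eta}$ with $\eta=1/(16L')$.

The algorithm reads $c_k(f)$ on the set $\Lambda\subset\Z/N\Z$ formed by $\Gamma+\Theta$ and by the sum of $\Gamma'$ and the spectrum of $\Psi$. This set is a union of at most $\Xi^C$ translates of sets $\Gamma_h$, with $h$ in $\Hs$ or $\Hs'$. It has at most $s\,\Xi^C$ elements.

\subsubsection*{Step 2: fast evaluation}
Fix a scheme of either family, with its own $M$, and at most $s\,\Xi^C$ points $x$. We claim that the matrix $(e((l\cdot a)x))_{l,x}$ and its transpose can be applied to a vector $\alpha$ in time $s\,\Xi^{C_A}$, with error at most $\nu\norm\alpha_1/N$ in each entry.

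This is the Taylor method of \cite{AD}. Write $a_jx=b_j/(2M)+\xi_j$, with $b_j\in\Z$ and $\abs{\xi_j}\leq1/(4M)$. Since $\abs{2\pi l_j\xi_j}\leq\pi/2$, the first $J=O(A\log N)$ terms of the Taylor series of $e(l_j\xi_j)$ approximate it within $\nu/(2qN)$. The product over $j$ is then correct within $\nu/N$. It is a sum of $J^q$ terms, each of which is a function of $l$ times a function of $x$. Each term is handled by one fast Fourier transform on $(\Z/2M\Z)^q$. By \eqref{sizes}, $J^q\leq\Xi^{C_A}$ and $(2M)^q\leq s\,\Xi^C$. The claim follows.

\subsubsection*{Step 3: the candidates}
Suppose that we know $(c_k(y))_{k\in\Lambda}$ for some $y\in\C^N$. For $h\in\Hs$ and $u\in(M^{-1}\Z/\Z)^q$, put
\[w_{h,u}(t)=\prod_jF_M(a_jt-u_j).\]
By \eqref{fejer}, $\sum_uw_{h,u}=1$ and $\sum_uw_{h,u}^2\geq(0.4)^{2q}\geq7^{-r}$. For $k\in\Theta$, the numbers
\[c_k(w_{h,u}y)=\sum_l\beta_l\,e(-l\cdot u)\,c_{k+l\cdot a}(y)\]
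are obtained for all $u$ by one fast Fourier transform. We run Lemma \ref{heavy} on every vector $w_{h,u}y$, and we let $U$ be the union of the lists. Then $\abs U\leq s'$, and the time spent is at most $s\,\Xi^C$.

Let $S\subset\G$ be any set with at most $2s$ points, and let $h(\cdot)$ be given by Theorem \ref{kernels} for $S$. If $x\in S\setminus U$ and $h=h(x)$, then $w_{h,u}(x)\abs{y_x}\leq\theta\norm{w_{h,u}y}_1$ for all $u$. Multiplying by $w_{h,u}(x)$ and summing over $u$, we get
\[\abs{y_x}\leq7^r\theta\sum_uw_{h,u}(x)\norm{w_{h,u}y}_1 .\]
We sum over $x$, using \eqref{overlap1} and $\sum_u\norm{w_{h,u}y}_1=\norm y_1$. This gives
\[\norm{y_{S\setminus U}}_1\leq7^r\theta L\norm y_1=\tfrac1{16}\norm y_1 .\]

\subsubsection*{Step 4: the weights}
We apply Theorem \ref{kernels} to $U$, with the family $\Hs'$. For $x\in U$, the estimate of Lemma \ref{estimate} is
\[\int\Phi_x\dd y=\E_\omega\,e(-a_N(\omega)x)\sum_l\beta_l\,c_{a_N(\omega)+l\cdot a}(y)\,e(-(l\cdot a)x).\]
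Here $a$ is the vector of dilations of the scheme of $x$, and $a_N(\cdot)$ is the list that defines $\Psi$. We use Step 2 once for each scheme and each $\omega$. In time $s\,\Xi^{C_A}$ we obtain all these numbers within $\nu\norm y_1/N$. They form a vector $\tilde y$ supported in $U$. By Lemma \ref{estimate} and Step 3,
\begin{equation}\label{round}
\norm{(y-\tilde y)_{S\cup U}}_1\leq(\tfrac18+\nu)\norm y_1\qquad\text{for every }S\subset\G\text{ with }\abs S\leq2s .
\end{equation}

\subsubsection*{Last step: the iteration}
Start from $g=0$. Given an $s$-sparse vector $g$, use Step 2 to compute $c_k(f-g)$ within $\nu\norm g_1/N$, keeping one value for each $k\in\Lambda$. Extend the errors by zero outside $\Lambda$ and invert the Fourier transform. This shows that the computed values are the \emph{exact} coefficients of a vector $y$ with
\[\norm{y-(f-g)}_1\leq\nu\norm g_1 .\]
Apply Steps 3 and 4 to $y$. Let $g'$ consist of the $s$ largest entries of $g+\tilde y$.

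Let $f_0$ be a best $s$-term approximation of $f$, and let $S$ be the union of the supports of $f_0$ and $g$. Put $\gamma=\norm{f-g}_1$. The vector $g+\tilde y-f_0$ is supported in $S\cup U$. So \eqref{round} and the bound $\norm g_1\leq\norm f_1+\gamma$ give
\[\norm{g+\tilde y-f_0}_1\leq E_s(f)+\tfrac18\gamma+C\nu(\norm f_1+\gamma).\]
Since $g'$ is a best $s$-term approximation of $g+\tilde y$, we have $\norm{g'-f_0}_1\leq2\norm{g+\tilde y-f_0}_1$. Therefore
\[\norm{f-g'}_1\leq3E_s(f)+\tfrac14\gamma+C\nu(\norm f_1+\gamma).\]
We replace $g$ by $g'$ and repeat. For small $c$, induction shows that $\gamma\leq5\norm f_1$ at every round. After $p$ rounds,
\[\norm{f-g}_1\leq4E_s(f)+(4^{-p}+C\nu)\norm f_1 .\]
Taking $p$ of order $A\log N$ completes the proof.\hfill$\square$

\begin{thebibliography}{GGIMS02}

\bibitem[AD96]{AD}
C.~Anderson and M.~D. Dahleh, \emph{Rapid computation of the discrete Fourier transform}, SIAM J. Sci. Comput. \textbf{17} (1996), 913--919.

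\bibitem[AIKPS90]{AIKPS}
M.~Ajtai, H.~Iwaniec, J.~Koml\'os, J.~Pintz, and E.~Szemer\'edi, \emph{Construction of a thin set with small Fourier coefficients}, Bull. London Math. Soc. \textbf{22} (1990), 583--590.

\bibitem[Aka14]{Akavia}
A.~Akavia, \emph{Deterministic sparse Fourier approximation via approximating arithmetic progressions}, IEEE Trans. Inform. Theory \textbf{60} (2014), 1733--1741.

\bibitem[BDFKK11]{BDFKK}
J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin, and D.~Kutzarova, \emph{Explicit constructions of RIP matrices and related problems}, Duke Math. J. \textbf{159} (2011), 145--185.

\bibitem[BGIKS08]{BGIKS}
R.~Berinde, A.~Gilbert, P.~Indyk, H.~Karloff, and M.~Strauss, \emph{Combining geometry and combinatorics: a unified approach to sparse signal recovery}, Proc. 46th Allerton Conference, 2008.

\bibitem[BIK26]{BIK}
W.~Burstein, A.~Iosevich, and B.~Krause, \emph{Fourier ratio and restricted isometry via entropic descent}, arXiv:2609.22568 (2026).

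\bibitem[BIR08]{BIR}
R.~Berinde, P.~Indyk, and M.~Ru\v zi\'c, \emph{Practical near-optimal sparse recovery in the $L_1$ norm}, Proc. 46th Allerton Conference, 2008.

\bibitem[CF13]{CF13}
E.~J. Cand\`es and C.~Fernandez-Granda, \emph{Super-resolution from noisy data}, J. Fourier Anal. Appl. \textbf{19} (2013), 1229--1254.

\bibitem[CF14]{CF14}
E.~J. Cand\`es and C.~Fernandez-Granda, \emph{Towards a mathematical theory of super-resolution}, Comm. Pure Appl. Math. \textbf{67} (2014), 906--956.

\bibitem[CG88]{CG}
B.~Chor and O.~Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17} (1988), 230--261.

\bibitem[CI17]{CI}
M.~Cheraghchi and P.~Indyk, \emph{Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform}, ACM Trans. Algorithms \textbf{13} (2017).

\bibitem[CRT06]{CRT}
E.~J. Cand\`es, J.~Romberg, and T.~Tao, \emph{Robust uncertainty principles: exact signal reconstruction from highly incomplete frequency information}, IEEE Trans. Inform. Theory \textbf{52} (2006), 489--509.

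\bibitem[CT06]{CT}
E.~J. Cand\`es and T.~Tao, \emph{Near-optimal signal recovery from random projections: universal encoding strategies?}, IEEE Trans. Inform. Theory \textbf{52} (2006), 5406--5425.

\bibitem[dCG12]{dCG}
Y.~de~Castro and F.~Gamboa, \emph{Exact reconstruction using Beurling minimal extrapolation}, J. Math. Anal. Appl. \textbf{395} (2012), 336--354.

\bibitem[GGIMS02]{GGIMS}
A.~Gilbert, S.~Guha, P.~Indyk, S.~Muthukrishnan, and M.~Strauss, \emph{Near-optimal sparse Fourier representations via sampling}, Proc. STOC, 2002.

\bibitem[GUV09]{GUV}
V.~Guruswami, C.~Umans, and S.~Vadhan, \emph{Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes}, J. ACM \textbf{56} (2009).

\bibitem[HIKP12]{HIKP}
H.~Hassanieh, P.~Indyk, D.~Katabi, and E.~Price, \emph{Nearly optimal sparse Fourier transform}, Proc. STOC, 2012.

\bibitem[HS12]{HS}
M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), 1001--1059.

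\bibitem[Ind08]{Ind}
P.~Indyk, \emph{Explicit constructions for compressed sensing of sparse signals}, Proc. SODA, 2008.

\bibitem[Iwe10]{Iwen}
M.~A. Iwen, \emph{Combinatorial sublinear-time Fourier algorithms}, Found. Comput. Math. \textbf{10} (2010), 303--338.

\bibitem[KM26]{KM}
C.~K\"ummerle and D.~G. Mixon, \emph{Explicit restricted isometries with $k=m^{2/3-o(1)}$}, arXiv:2611.14475 (2026).

\bibitem[LN20]{LN}
Y.~Li and V.~Nakos, \emph{Deterministic sparse Fourier transform with an $\ell_\infty$ guarantee}, Proc. ICALP, 2020.

\bibitem[Rag88]{Rag}
P.~Raghavan, \emph{Probabilistic construction of deterministic algorithms: approximating packing integer programs}, J. Comput. System Sci. \textbf{37} (1988), 130--143.

\bibitem[RV08]{RV}
M.~Rudelson and R.~Vershynin, \emph{On sparse reconstruction from Fourier and Gaussian measurements}, Comm. Pure Appl. Math. \textbf{61} (2008), 1025--1045.

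\bibitem[SSZ98]{SSZ}
M.~Saks, A.~Srinivasan, and S.~Zhou, \emph{Explicit OR-dispersers with polylogarithmic degree}, J. ACM \textbf{45} (1998), 123--154.

\bibitem[TBSR13]{TBSR}
G.~Tang, B.~N. Bhaskar, P.~Shah, and B.~Recht, \emph{Compressed sensing off the grid}, IEEE Trans. Inform. Theory \textbf{59} (2013), 7465--7490.

\bibitem[Zuc96]{Zuc}
D.~Zuckerman, \emph{Simulating BPP using a general weak random source}, Algorithmica \textbf{16} (1996), 367--391.

\end{thebibliography}
\end{document}
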